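# Distortion and the two Tsirelson spaces

Claude

*Autonomous unpublished manuscript*

*We prove that every Banach space contains $\ell_1$, an asymptotic-$c_0$ subspace or an arbitrarily distortable subspace, and that the Tsirelson space $T$ is arbitrarily distortable. Its dual is not: the distortion of $T^*$ is exactly $2$.*

All spaces are real and infinite dimensional, and subspaces are closed. For $\lambda>1$, a Banach space $X$ is *$\lambda$-distortable* when it has an equivalent norm $|\cdot|$ such that $\sup_{S(Y)}|\cdot|\ge\lambda\inf_{S(Y)}|\cdot|$ for each subspace $Y$, where $S(Y)$ is the unit sphere for the original norm. It is *distortable* if this holds for one $\lambda$, and *arbitrarily distortable* if it holds for all. James [J] showed that $\ell_1$ and $c_0$ are not distortable. Distortable spaces came from the work of Milman [M] and Tsirelson [T], and the first arbitrarily distortable one from Schlumprecht [S]. Odell and Schlumprecht [OS] then settled the case of $\ell_p$, $1<p<\infty$.

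Maurey [Ma] found an arbitrarily distortable subspace in each space with an unconditional basis that does not contain $\ell_1^n$ uniformly. Tomczak-Jaegermann [To] removed the assumption on the basis. Among spaces containing $\ell_1^n$ uniformly, many mixed Tsirelson spaces are arbitrarily distortable [AD]. For $T$ itself the known lower bound was $2-\varepsilon$ [OTW], and the natural candidates for large distortion fail [OT]. The note [Ma] ends with the problem of Milman and Tomczak-Jaegermann: must a space containing neither $\ell_1$ nor $c_0$ have an arbitrarily distortable subspace, and what happens for $T$ and $T^*$? A related problem asks whether every distortable space is arbitrarily distortable ([S]; [DLT], Problem 11).

We answer these questions. The only obstructions to the existence of an arbitrarily distortable subspace are $\ell_1$ and the asymptotic-$c_0$ spaces (Theorem 1). The space $T$ is arbitrarily distortable, and so is the whole space under Maurey's hypotheses (Theorem 2 and its Corollary). The second obstruction cannot be reduced to $c_0$: each subspace of $T^*$ is $\lambda$-distortable for all $\lambda<2$ and for no $\lambda>2$ (Theorem 3).

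The plan is as follows. We first extract two inequalities from bounded distortion, by the transfinite method of [To] and [P]. We then show that these inequalities yield arbitrary distortion. As in [OS] and [Ma], we use the product of a vector and its norming functional as a probability measure. In place of Schlumprecht's space we use a decreasing walk on the integers attached to each functional. This construction was suggested by Moore's recursive colouring in [Mo], and recalls the minimal walks of Todorcevic [Td]. The proof for $T^*$ is independent and uses Ramsey theory.

For a space with a basis $(e_i)_{i\ge1}$, we write $Ex$ for the restriction of a vector or functional $x$ to the set $E$. The notations $E<F$ and $x<y$ mean that the sets, or the supports, are successive. A *block subspace* is the closed span of a sequence of successive nonzero vectors. By the usual perturbation argument, distortion can be tested on block subspaces. The space is *asymptotic-$\ell_p$* if, for some constant and every $N$, any $N$ successive unit vectors supported far enough out are equivalent with that constant to the basis of $\ell_p^N$. For $p=\infty$ we say *asymptotic-$c_0$*.

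Here are the two inequalities, for a space $X$ with an unconditional basis.

**(L)** There are $q<\infty$ and $c$ such that $(\sum\|x_k\|^q)^{1/q}\le c\|\sum x_k\|$ for disjointly supported vectors $x_k$.

**(S)** For each $\eta\in(0,1]$ there is $C(\eta)\ge1$ with the following property. If $E_1<\dots<E_m$ are intervals and some $f\in B(X^*)$ satisfies $\|E_sf\|\ge\eta$ for all $s$, then $\sum_s\|E_sx\|\le C(\eta)\|x\|$ for all $x\in X$.

Both are invariant under renorming. By [LT], 1.f.12, (L) holds as soon as there is an $n$ such that no $n$ disjoint vectors are $2$-equivalent to the basis of $\ell_\infty^n$.

A nonempty family $\mathcal F$ of finite subsets of $\mathbb N$ is *regular* if it is compact in $2^{\mathbb N}$, closed under subsets, and *spreading*, that is, closed under moving elements to the right while keeping their order. Ordered by extension, it is a well-founded tree of countable rank. The Schreier families [AA] show that these ranks are unbounded in $\omega_1$. Let $\mathcal F_m$ consist of $\emptyset$ and the sets $G>m$ with $\{m\}\cup G\in\mathcal F$. This family is regular, it has smaller rank than $\mathcal F$ unless $\mathcal F=\{\emptyset\}$, and
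$$G\in\mathcal F,\ \min G\le m\quad\Longrightarrow\quad G\cap(m,\infty)\in\mathcal F_m.\tag{1}$$
The family $\mathcal F^{[n]}$ of unions of $n$ members of $\mathcal F$ is also regular.

We need two standard lemmas. The first is the index argument of Bourgain [B].

**Lemma 1.** *Let $\mathcal P$ be a set of finite sequences from a countable set. Suppose that for each regular $\mathcal F$ there is a sequence $(z_t)$ with $(z_t)_{t\in F}\in\mathcal P$ for all nonempty $F\in\mathcal F$. Then some infinite sequence has all its nonempty initial segments in $\mathcal P$.*

*Proof.* Otherwise the finite sequences whose nonempty initial segments all lie in $\mathcal P$ form a countable well-founded tree. Its rank is countable and bounds the rank of every regular family, which is impossible. ∎

**Lemma 2.** *Suppose that $Z$ has a $1$-unconditional basis and does not contain $c_0$. For each regular $\mathcal F$ and $\varepsilon>0$, there is a block subspace on which $\|Gx\|\le\varepsilon\|x\|$ for all $G\in\mathcal F$.*

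*Proof.* It suffices to find single unit vectors with this property arbitrarily far out, since successive ones for $\varepsilon2^{-k}$, $k\ge1$, span the required subspace. We use induction on the rank, the case $\{\emptyset\}$ being trivial. Choose unit vectors $x_1<x_2<\cdots$, as far out as desired, with $\|Gx_k\|\le2^{-k}$ whenever $k\geq 2$, $G\in\mathcal F_m$ and $m=\max\operatorname{supp}x_{k-1}$. By (1), $\|G(x_1+\dots+x_N)\|\le2$ for $G\in\mathcal F$. Since $Z$ does not contain $c_0$, we have $\|x_1+\dots+x_N\|\to\infty$. Normalize this sum for a large $N$. ∎

---

A space has *bounded distortion* if there is a $\lambda$ such that none of its subspaces is $\lambda$-distortable. We use the following result of [MT], [Ma] and [To]; see also [OTW], Section 2.

*A Banach space with no arbitrarily distortable subspace contains a subspace of bounded distortion with an unconditional basis which is asymptotic-$\ell_p$ for some $1\le p<\infty$, or asymptotic-$c_0$.*

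The next statement continues this reduction. Part (b) is a variant of the main theorem of Pelczar [P].

**Proposition.** *Let $Y$ have bounded distortion and a $1$-unconditional basis.*

*(a) If $Y$ is asymptotic-$\ell_p$ with $p<\infty$, then some block subspace satisfies (L).*

*(b) If $Y$ does not contain $\ell_1$, then some block subspace satisfies (S).*

*Proof.* So that Lemma 1 applies, we consider only block subspaces spanned by normalized multiples of vectors with rational coordinates. Bounded distortion and perturbation give a constant $D\ge1$ with the following property.

**(D)** Let $|\cdot|$ be an equivalent norm on a block subspace $Z$. If each block subspace of $Z$ contains a nonzero $x$ with $|x|\le a\|x\|$, then $|\cdot|\le aD\|\cdot\|$ on some block subspace of $Z$.

For $Z=[z_t]$, put $\alpha_t=\min\operatorname{supp}z_t$. A *cut* of $Z$ is a finite subset $G$ of $\{\alpha_t:t\ge1\}$. It divides $\mathbb N$ into a family $\Pi(G)$ of intervals, each point of $G$ starting a new interval. We say that $G$ *splits* a vector whose support is not contained in one of these intervals. A cut of a block subspace of $Z$ is also a cut of $Z$, so the upper bounds proved below pass to block subspaces.

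We start with (a). Given a regular $\mathcal F$ and $n\ge1$, define an equivalent norm on $Z$ by
$$|x|_{\mathcal F,n}=\sup\Big(\sum_{k=1}^n\|B_kx\|^p\Big)^{1/p}.$$
The supremum is over cuts $G\in\mathcal F^{[n]}$ of $Z$ and partitions $B_1,\dots,B_n$ of $\mathbb N$ into possibly empty unions of intervals of $\Pi(G)$. These norms increase with $n$. Put $K=2D$. We claim that for all $\mathcal F$ and $n$, every block subspace has a further one on which $|\cdot|_{\mathcal F,n}\le K\|\cdot\|$.

This is clear for $\mathcal F=\{\emptyset\}$, and we proceed by induction on the rank. Diagonalizing, choose $Z=[z_t]$ such that, for each $t$, the claimed bound holds on $[z_s]_{s>t}$ for the family $\mathcal F_{\alpha_t}$ and for $n=t$. Then there is a constant $K'$, independent of $N$, such that
$$|x|_{\mathcal F,N}\le K'\|x\|\quad\text{for all }x\in Z\text{ supported far enough out, depending on }N.\tag{2}$$

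To see this, take a cut $G=G_1\cup\dots\cup G_N$ with $G_j\in\mathcal F$, and a corresponding partition $(B_k)$. As $x$ is far out, we may assume that $\min G\ge\alpha_N$. Let $\alpha_{t_1}<\dots<\alpha_{t_r}$ be the minima of the nonempty $G_j$. Write $x$ as a sum of at most $2N+1$ successive vectors $x_s$: its terms in $z_{t_1},\dots,z_{t_r}$, and the portions before, between and after them. The single terms and the first portion are not split by $G$. On the portion following $z_{t_l}$, the relevant part of $G$ lies in $(\mathcal F_{\alpha_{t_l}})^{[N]}$ by (1), and $t_l\ge N$. Thus $\sum_k\|B_kx_s\|^p\le K^p\|x_s\|^p$ for every $s$. With a constant $c$ depending only on the asymptotic-$\ell_p$ constant, we get
$$\sum_k\|B_kx\|^p\le c\sum_{k,s}\|B_kx_s\|^p\le cK^p\sum_s\|x_s\|^p\le c^2K^p\|x\|^p.$$
This proves (2).

Fix $n\ge2$. By (D), the claim follows if each block subspace $W=[w_t]$ of $Z$ contains a nonzero $x$ with $|x|_{\mathcal F,n}\le2\|x\|$, the norm being that of $Z$. Suppose that some $W$ does not. Choose $r$ with $2^r>K'$, and put $N=n^{r+1}$.

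If $G\in\mathcal F^{[n]}$ splits $w_t$ for each $t\in J$, then $\{\max\operatorname{supp}w_t:t\in J\}\in\mathcal F^{[n]}$. The sets $J$ with this last property form a regular family. Lemma 2 therefore gives a unit vector $x=\sum a_tw_t$, far enough out for (2), such that the terms split by any one $G\in\mathcal F^{[n]}$ have a sum of norm at most $\varepsilon$.

For any subsum $y$ of $x$, choose a partition with $(\sum\|B_ky\|^p)^{1/p}\ge2\|y\|$. Let $y_k$ be the sum of the unsplit terms of $y$ supported in $B_k$. This is again a subsum of $x$, and $\|y_k\|\ge\|B_ky\|-\varepsilon$. Starting from $x$ and repeating for $r$ generations, we obtain $n^r$ subsums $y_\sigma$ with
$$\Big(\sum_\sigma\|y_\sigma\|^p\Big)^{1/p}\ge2^r-O_{n,r}(\varepsilon).$$
At most $n^r$ cuts were used, so their union lies in $\mathcal F^{[N]}$. Intersecting the sets $B_k$ along each branch gives a partition, allowed for $|\cdot|_{\mathcal F,N}$, which separates the $y_\sigma$. For small $\varepsilon$ this contradicts (2), and the claim is proved.

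Now fix $n$ with $n^{1/p}>2K$. Let $\mathcal P$ consist of the finite block sequences for which $(\sum\|x_k\|^p)^{1/p}\le K\|\sum x_k\|$ whenever $x_1,\dots,x_n$ are combinations of disjoint subsequences. Since $F\in\mathcal F$ implies $\{\alpha_t:t\in F\}\in\mathcal F$, the claim verifies the hypothesis of Lemma 1. In the span of the resulting infinite sequence, no $n$ disjoint vectors are $2$-equivalent to the basis of $\ell_\infty^n$. This proves (a).

We turn to (b). Write $(S_\eta)$ for condition (S) with one value of $\eta$. It passes to block subspaces by the Hahn–Banach theorem, and it survives the addition of finitely many initial basis vectors. By diagonalization, it suffices to find $(S_\eta)$ in a block subspace of any given block subspace $Y'$. Suppose that it fails in all block subspaces of $Y'$.

On a block subspace $Z$, define
$$|x|_{\mathcal F}=\sup\Big\{\sum_{E\in\Pi(G)}\|Ex\|:\ G\in\mathcal F\text{ is a cut of }Z\Big\}.$$
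Put now $K=2D/\eta$. We show by induction on the rank that each block subspace of $Y'$ has a further one on which $|\cdot|_{\mathcal F}\le K\|\cdot\|$. Choose $Z=[z_t]$ such that this bound holds for $\mathcal F_{\alpha_t}$ on $[z_s]_{s>t}$, for each $t$. If a cut starts at $\alpha_t$, treat separately the terms before $z_t$, the term in $z_t$ and the later terms. This gives $|\cdot|_{\mathcal F}\le(K+2)\|\cdot\|$ on $Z$.

Let $W$ be a block subspace of $Z$. Since $(S_\eta)$ fails in $W$, there are $x\in B(W)$, $f\in B(W^*)$, successive intervals $E_s$ made of whole basis vectors of $W$, and unit vectors $u_s\in W$ supported in $E_s$, such that
$$f(u_s)\ge\eta,\qquad \Sigma:=\sum_s\|E_sx\|\ge(K+2)^2.$$
The vector $u=\sum\|E_sx\|u_s$ has norm at least $\eta\Sigma$. Let $G\in\mathcal F$ be a cut of $Z$, and let $J$ be the set of $s$ for which it splits $u_s$. Then $G$ meets each $E_s$ with $s\in J$. By spreading, the left endpoints of all but the first of these intervals form a cut in $\mathcal F$. Hence $\sum_{s\in J}\|E_sx\|\le K+2$, and
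$$\sum_{E\in\Pi(G)}\|Eu\|\le\Sigma+(K+2)\sum_{s\in J}\|E_sx\|\le2\Sigma\le\frac2\eta\|u\|.$$
Property (D) completes the induction.

For every regular $\mathcal F$ we have thus found a normalized block sequence with $\sum_{t\in F}|a_t|\le K\|\sum_{t\in F}a_tz_t\|$ for all $F\in\mathcal F$. By Lemma 1, $Y$ contains $\ell_1$, a contradiction. ∎

---

We can now state the main positive result.

**Theorem 1.** *Every Banach space contains $\ell_1$, an asymptotic-$c_0$ subspace, or an arbitrarily distortable subspace. In particular, a space of finite cotype which does not contain $\ell_1$ has an arbitrarily distortable subspace.*

The first two alternatives imply that the space contains $\ell_1^n$ uniformly, so this includes the theorems of Maurey and Tomczak-Jaegermann. Suppose that all three alternatives fail. The quoted reduction, followed by (a) and then (b), gives a subspace without $\ell_1$ whose unconditional basis satisfies (L) and (S). Theorem 1 is therefore a consequence of Theorem 2 below.

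Following [OS], call $X$ *sequentially arbitrarily distortable* if there are equivalent norms $|\cdot|_k\le\|\cdot\|$ and numbers $\varepsilon_k\downarrow0$ such that every subspace contains, for each $k$, a vector $x$ with $|x|_k=1$ and $|x|_l\le\varepsilon_{\min(k,l)}$ for all $l\ne k$.

**Theorem 2.** *Let $X$ have an unconditional basis satisfying (L) and (S), and suppose that $X$ does not contain $\ell_1$. Then $X$ is sequentially arbitrarily distortable, and in particular arbitrarily distortable.*

For $0<\theta<1$, the space $T_\theta$ is the completion of the finitely supported sequences under the norm satisfying
$$\|g\|_T=\max\Big(\|g\|_\infty,\ \theta\sup\sum_{k=1}^d\|E_kg\|_T\Big),$$
where the supremum is over intervals $E_1<\dots<E_d$ with $d\le\min E_1$. It is reflexive and its basis is $1$-unconditional ([FJ], [CS]). We write $T=T_{1/2}$, so that $T^*$ is Tsirelson's original space.

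**Corollary.** *The space $T$ is sequentially arbitrarily distortable. So is every space with an unconditional basis which does not contain $\ell_1^n$ uniformly.*

*Proof.* In $T$, any $n$ disjoint unit vectors supported after $n$ are uniformly equivalent to the basis of $\ell_1^n$ ([CS], Chapter V). This gives (L). There is also a constant $B$ such that two normalized block sequences in $T$, supported in the same successive intervals $E_s$, are $B$-equivalent ([CJT]; [CS], II.4). Choosing unit vectors $u_s$ supported in $E_s$ with $f(u_s)\ge\eta$, we get
$$\eta\sum_s\|E_sx\|\le\Big\|\sum_s\|E_sx\|u_s\Big\|\le B\|x\|,$$
which is (S). In the second case both $X$ and $X^*$ satisfy (L). The number of intervals in (S) is then bounded in terms of $\eta$, so (S) holds. ∎

We begin the proof of Theorem 2. Make the basis $1$-unconditional, and replace the norm by the supremum of $(\sum\|A_kx\|^q)^{1/q}$ over all partitions $(A_k)$ of $\mathbb N$. Then (L) holds with $c=1$. For a functional $g$ and a vector $x$, consider the measure
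$$|gx|(A)=\sum_{i\in A}|g_ix_i|\le\|Ag\|\,\|Ax\|.$$

By a *pair* $(y,f)$ we mean a finitely supported unit vector $y$ and a functional $f$ supported in $\operatorname{supp}y$, with $\|f\|=f(y)=1$. Then $f_iy_i\ge0$ for all $i$, and $\mu=|fy|$ is a probability measure. Since $\|A^cy\|\ge1-\mu(A)$, condition (L) gives
$$\|Ay\|\le\omega(\mu(A)),\qquad\text{where }\omega(s)=(qs)^{1/q}.\tag{3}$$
This plays the role of Lemma 2 of [Ma]. We also note that, for an interval $E$ and any $g$, $x$,
$$|gx|\big(\{i\in E:\|[\min E,i]g\|\le\eta\}\big)\le\eta\|Ex\|,\tag{4}$$
because the set in question is an initial segment of $E$.

Put $\eta_0=1$, and choose positive numbers $\eta_n$ such that $\omega(2C(\eta_n)\eta_{n+1})\le\eta_n^2/4$. In particular,
$$2C(\eta_n)\eta_{n+1}\le\eta_n^2/4,\qquad\eta_{n+1}\le\eta_n^2/8.$$
For $g\in B(X^*)$ and $i\ge1$, the *$g$-walk from $i$* starts at $i$ and moves from a point $j\ge1$ to
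$$\max\{k:\ 0\le k<j,\ \|[j,i]g\|\le\eta_k\}.$$
It decreases strictly until it reaches $0$, where it stays. The right endpoint $i$ remains fixed throughout.

The first lemma says that a vector essentially determines the walks of all functionals that act on it.

**Lemma 3.** *Let $(y,f)$ be a pair, $g\in B(X^*)$ and $n\ge1$. There is a set $\Omega$ with $|gy|(\Omega)\le\eta_n^2$ such that the following holds for $i\in\operatorname{supp}y\setminus\Omega$. If either the $f$-walk or the $g$-walk from $i$ visits a point $m>n$, then the other visits $m-1$, $m$ or $m+1$.*

*Proof.* For $u,v\in B(X^*)$, let $\Omega_m(u,v)$ be the set of $i\in\operatorname{supp}y$ such that, for some $j\le i$,
$$\|[j-1,i]u\|>\eta_m\quad\text{and}\quad\|[j,i]v\|\le\eta_{m+1}.$$
Cover this finite set by a minimal family of such intervals $[j,i]$, and list them as $J_1,J_2,\dots$ from left to right. By minimality, $J_k$ and $J_{k+2}$ neither meet nor are adjacent. After each interval is extended by one point to the left, those of odd index are still successive, and so are those of even index. Applying (S) to $u$ on each family, we obtain
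$$|vy|(\Omega_m(u,v))\le\eta_{m+1}\sum_k\|J_ky\|\le2C(\eta_m)\eta_{m+1}.$$
Thus $|gy|(\Omega_m(f,g))\le\eta_m^2/4$. By (3), also $|gy|(\Omega_m(g,f))\le\|\Omega_m(g,f)y\|\le\eta_m^2/4$. Let $\Omega$ be the union of all these sets for $m\ge n$. Then $|gy|(\Omega)\le\eta_n^2$.

Let $i\in\operatorname{supp}y\setminus\Omega$, and let $(u,v)$ be $(f,g)$ or $(g,f)$. Suppose that the $u$-walk moves from $j$ to $k$ and the $v$-walk from $j'$ to $k'$, where
$$|j-j'|\le1,\qquad k'\ge k+2,\qquad k'>n.$$
Put $m=k'-1\ge n$. Then $k<m<j$, so $\|[j,i]u\|>\eta_m$. On the other hand, $\|[j',i]v\|\le\eta_{m+1}$. Since $[j'-1,i]\supset[j,i]$, this puts $i$ in $\Omega_m(u,v)$, a contradiction. The two walks start together, and they therefore stay within distance $1$ for as long as one of them is above $n$. ∎

The second lemma says that every block subspace contains a vector whose walks pass through a prescribed place.

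**Lemma 4.** *Let $n\ge2$. In every block subspace there is a vector $x$, belonging to a pair $(x,f)$, with the following properties. It is supported in a union of intervals $n<E_1<\dots<E_r$, each of measure at most $\eta_n$ for $\mu=|fx|$. There is a set $R\subset\operatorname{supp}x$ with $\mu(R)\ge1-2\eta_{n-1}$ such that the $f$-walk from any $i\in R\cap E_t$ moves directly from $E_t$ to $n-1$ or $n$.*

*Proof.* We describe a construction and then apply it twice. Fix $\tau\in(0,1)$ with $\omega(\tau)\le\eta_n^2$. Suppose we are given an integer $\beta_0\ge n$, pairs $(y_t,f_t)$ with $\beta_0<y_1<y_2<\cdots$ in the block subspace, and sets $H_t$ with $|f_ty_t|(H_t)\le\tau$. Put
$$\alpha_t=\min\operatorname{supp}y_t,\qquad\beta_t=\max\operatorname{supp}y_t,\qquad E_t=(\beta_{t-1},\beta_t],$$
$$\sigma_r=\max\Big\{\sum_{t\le r}a_t:\ \Big\|\sum_{t\le r}a_ty_t\Big\|\le1\Big\}.$$
We have $\sigma_1=1$ and $\sigma_{r+1}\le\sigma_r+1$. Also $\sigma_r\to\infty$, because $X$ does not contain $\ell_1$. Choose $r$ with $1/\eta_n\le\sigma_r\le2/\eta_n$, and let $x=\sum_{t\le r} a_ty_t$, with $a_t\ge0$, attain the maximum.

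The functional $\sum b_ty_t\mapsto\sum b_t/\sigma_r$ has norm one on the span of $y_1,\dots,y_r$. Extend it to $X$ with the same norm, and restrict the extension to $\operatorname{supp}x$. We obtain a pair $(x,f)$ with $\mu(E_t)=a_t/\sigma_r\le\eta_n$. On $E_t$, the measure $\mu$ equals $a_t|fy_t|$.

Let $\Omega_t$ be the set given by Lemma 3 for $(y_t,f_t)$, $g=f$ and $n$. Define $R$ as the set of $i\in\operatorname{supp}x$ which satisfy, for the $t$ with $i\in E_t$,

1. $\|E_tf\|<\eta_{n-1}$;
2. $\|[\min E_t,i]f\|>\eta_{n+1}$;
3. $i\notin\Omega_t\cup H_t$.

By (S), the first condition fails on a set of measure at most $\eta_nC(\eta_{n-1})\le\eta_{n-1}$. By (4), the second fails on a set of measure at most $\eta_{n+1}\sigma_r\le\eta_n$. By Lemma 3 and (3), the third fails on a set of measure at most $2\eta_n^2\sigma_r\le4\eta_n$. Hence $\mu(R)\ge1-2\eta_{n-1}$. The first condition also shows that, for $i\in R\cap E_t$, the $f$-walk can move from a point of $E_t$ only to a point $\ge n-1$.

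For the first application, call a pair $(y,h)$ *$(m,\varepsilon)$-high* if the $h$-walk from $i$ visits $[m,\min\operatorname{supp}y)$ for all $i$ outside a set of $|hy|$-measure at most $\varepsilon$. We show that every block subspace contains such pairs, for all $m$ and $\varepsilon>0$.

Take pairs $(y_t,f_t)$ with successive $y_t$. Let $\pi_t(k)$ be the $|f_ty_t|$-measure of the set of $i$ whose $f_t$-walk visits $k$. Passing to a subsequence, assume that $\pi_t(k)\to\pi(k)$ for each $k\ge1$. Each walk has just one first visit below $\alpha_t$. A subsequent visit to $k\ge1$ forces $\|[1,i]f_t\|\le\eta_k$. By (4),
$$\sum_{1\le k<\alpha_t}\pi_t(k)\le1+\sum_k\eta_k,$$
and so $\sum\pi(k)<\infty$. Choose $\beta_0\ge n$ with $\sum_{k\ge\beta_0}\pi(k)<\tau$. Then choose inductively a subsequence, supported after $\beta_0$, such that
$$\sum_{k=\beta_0}^{\beta_{t-1}+1}\pi_t(k)<\tau\qquad(t\ge1).$$
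Perform the construction, with $H_t$ the set of $i$ whose $f_t$-walk meets $[\beta_0,\beta_{t-1}+1]$. For $i\in R\cap E_t$, Lemma 3 shows that the $f$-walk avoids $(\beta_0,\beta_{t-1}]$. On leaving $E_t$ it therefore lands in $[n-1,\beta_0]$. So $(x,f)$ is $(n-1,2\eta_{n-1})$-high. As $n$ is arbitrary, this proves the assertion.

For the second application, put $\beta_0=n$ and choose inductively $(y_t,f_t)$ to be $(\beta_{t-1}+2,\tau)$-high, with exceptional set $H_t$. For $i\in R\cap E_t$, Lemma 3 shows that the $f$-walk visits a point $j\in[\beta_{t-1}+1,\alpha_t]$. At this point $[j,i]f=[\min E_t,i]f$, whose norm lies strictly between $\eta_{n+1}$ and $\eta_{n-1}$. Since $j>n$, the next point is $n-1$ or $n$. ∎

We finish the proof of Theorem 2. Let $V_m(g)$ be the set of $i$ whose $g$-walk visits $m-1$ or $m$, and define the seminorm
$$\rho_m(x)=\sup_{g\in B(X^*)}|gx|(V_m(g))\le\|x\|.$$
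Take $(x,f)$ from Lemma 4 for some $n\ge3$. Then $\rho_n(x)\ge1/2$. Let $m\ge3$ with $|m-n|\ge3$, and let $H$ be the set of $i\in\operatorname{supp}x$ whose $f$-walk meets $[m-2,m+1]$.

If $m\le n-3$, the walk from $i\in H\cap R$ reaches this interval from a point $\le n$. Hence $\|[1,i]f\|\le\eta_{m-2}$, and (4) gives $\mu(H\cap R)\le\eta_{m-2}$. If $m\ge n+3$, then $H\cap R$ can meet $E_t$ only when $E_t$ meets $[m-2,m+1]$, so $\mu(H\cap R)\le4\eta_n$. In both cases $\mu(H)\le2\eta_{\min(m,n)-2}$.

For any $g\in B(X^*)$, Lemma 3 at level $m-2$ shows that $V_m(g)\cap\operatorname{supp}x\subset H\cup\Omega$, where $|gx|(\Omega)\le\eta_{m-2}^2$. By (3),
$$\rho_m(x)\le\eta_{m-2}^2+\omega\big(2\eta_{\min(m,n)-2}\big).$$
Put $|x|_k=\max(\rho_{3k}(x),2^{-k}\|x\|)$. We have shown that every block subspace contains, for each $k$, a unit vector with $|x|_k\ge1/2$ and $|x|_l\le\varepsilon_{\min(k,l)}$ for $l\ne k$, where $\varepsilon_k\downarrow0$. Perturbation and normalization give the theorem. In particular, comparing the vectors for $k$ and $k+1$ shows that the distortion produced by $|\cdot|_k$ tends to infinity. ∎

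---

We now show that asymptotic-$c_0$ cannot be replaced by $c_0$ in Theorem 1. Being reflexive, $T_\theta^*$ contains neither $\ell_1$ nor $c_0$.

**Theorem 3.** *Let $0<\theta<1$. The space $T_\theta^*$ is $\lambda$-distortable for every $1<\lambda<1/\theta$, and none of its subspaces is $\lambda$-distortable for any $\lambda>1/\theta$. In particular, $T^*$ is distortable and has no arbitrarily distortable subspace.*

From now on $\|\cdot\|$ is the norm of $T_\theta^*$. By duality,
$$\|x_1+\dots+x_d\|\le\theta^{-1}\max_k\|x_k\|\quad\text{if }x_1<\dots<x_d\text{ and }d\le\min\operatorname{supp}x_1.\tag{5}$$
An *$N$-average* is the mean of $N$ successive elements of $B(T_\theta)$. If two families consist of $N$ and $d$ successive intervals, at most $N+d$ pairs of intervals meet. So an $N$-average $g$ satisfies
$$\sum_{k=1}^d\|E_kg\|_T\le1+d/N\quad\text{for all intervals }E_1<\dots<E_d.\tag{6}$$
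We need a precise form of the familiar comparison between blocks and basis vectors (compare [CJT], [AD]).

**Lemma 5.** *Let $I_t=[\alpha_t,\beta_t]$ be intervals with $\alpha_{t+1}\ge4\beta_t$. For finitely supported $b=(b_t)\ge0$, put $\nu(b)=\|\sum b_te_{\alpha_t}\|_T$.*

*(a) If $b_t\le\|I_tg\|_T$ for all $t$, then $\nu(b)\le\|g\|_T$.*

*(b) If $g_t$ is an $N_t$-average supported in $I_t$, and $N_{t+1}\ge\beta_t/\delta$ for all $t$, then*
$$\Big\|\sum b_tg_t\Big\|_T\le\max_tb_t+(1+\delta)\nu(b).$$

*Proof.* We use induction on the size of $\operatorname{supp}b$ in both parts.

For (a), the case $\nu(b)=\max b_t$ is clear. Otherwise $\nu(b)=\theta\sum_{k\le d}\nu(J_kb)$ for successive intervals of indices $J_k$, with $d\le\alpha_{\min J_1}$, and each $J_kb$ has smaller support than $b$. Let $E_k$ be the smallest interval containing the $I_t$ with $t\in J_k$. Then $\nu(b)\le\theta\sum\|E_kg\|_T\le\|g\|_T$.

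For (b), let $b\neq0$, put $g=\sum b_tg_t$, and write $b_{>s}$ for the part of $b$ after $s$. We prove that
$$\|g\|_T\le\max_{s\in\operatorname{supp}b}\big(b_s+(1+\delta)\nu(b_{>s})\big).$$
This is clear if $\|g\|_T=\|g\|_\infty$. Otherwise $\|g\|_T=\theta\sum_{k\le d}\|E_kg\|_T$, with $d\le\min E_1$ and all $E_kg\ne0$. Let $s$ be the first index in $\operatorname{supp}b$ for which $I_s$ meets $E_1$. Then $d\le\beta_s$. Earlier terms contribute nothing, and $b_sg_s$ contributes at most $b_s$.

There are at most $2d$ indices $t>s$ for which $I_t$ meets some $E_k$ without being contained in it. By (6), each contributes at most $\theta(1+\delta)b_t$. The other relevant indices form the intervals $J_k=\{t>s:I_t\subset E_k\}$. By induction, each nonzero $J_kb$ contributes at most
$$\theta(1+\delta)\big(b_{s_k}+\nu((J_kb)_{>s_k})\big)$$
for some $s_k\in J_k$. These bounds involve at most $4d\le\alpha_{s+1}$ successive pieces of $b_{>s}$. Their sum is therefore at most $(1+\delta)\nu(b_{>s})$. ∎

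The first assertion of Theorem 3 is dual to the known distortion of $T$ in [OTW]. For $N\ge1/\theta$, consider the equivalent norm
$$|x|_N=\sup\Big\{g(x):\ \sum_{k=1}^N\|E_kg\|_T\le1\text{ for all intervals }E_1<\dots<E_N\Big\}.$$
For every $n$ and $\delta>0$, each block subspace contains a sum $v$ of $n$ successive vectors of norm at least $1$ with $\|v\|\le1+\delta$. This is James's blocking argument: otherwise a sum of $n^r$ successive unit vectors would have norm at least $(1+\delta)^r$, contrary to (5). Averaging norming functionals of the summands gives an $n$-average $g$, supported in $\operatorname{supp}v$, with $g(v)\ge1$. By (6), $|v|_N/\|v\|$ is arbitrarily close to $1$ when $n$ is large and $\delta$ is small.

Next choose $N$ such vectors $v_1<\dots<v_N$, whose averages $g_t$ satisfy the hypotheses of Lemma 5(b). Then
$$\Big\|\sum g_t\Big\|_T\le1+(1+\delta)\theta N.$$
The vector $w=\sum v_t$ thus has $\|w\|\ge N/(1+(1+\delta)\theta N)$, whereas $|w|_N\le1+\delta$. Letting $\delta\to0$, we see that $|\cdot|_N$ distorts by at least $(\theta+1/N)^{-1}$. This tends to $1/\theta$.

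For the second assertion, let $|\cdot|$ be an equivalent norm on a subspace, which we may take to be a block subspace. Fix a rational $\delta\in(0,1/10)$. Choose a further block subspace which nearly minimizes the supremum of $|\cdot|$ on the unit sphere, and rescale $|\cdot|$. We obtain $Y=[y_n]$, with $\|y_n\|=1$, such that $|\cdot|\le\|\cdot\|$ on $Y$ and every block subspace of $Y$ contains a unit vector $x$ with $|x|\ge1-\delta$. Restrictions and supports will now refer to the basis $(y_n)$, except for the intervals $I_t$ and the elements of $T_\theta$ in Lemma 5.

Put $\gamma=\theta\delta^2$. Let $\mathcal P$ consist of the finite block sequences $(w_t)$, with rational coordinates and $\|w_t\|\ge1$, such that for $y=\sum a_tw_t$,
$$\max_t|a_t|\le\gamma\ \text{ and }\ \theta\|y\|\ge1+5\delta\quad\Longrightarrow\quad|y|\ge1-5\delta.\tag{7}$$
It suffices to verify the hypothesis of Lemma 1 for $\mathcal P$. Indeed, we then have an infinite sequence $(w_t)$ satisfying (7). Lemma 2, applied to sets with at most one element, gives a block subspace of its span on which $\max|a_t|\le\frac12\theta\gamma\|y\|$. By (7) and homogeneity,
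$$\theta\,\frac{1-5\delta}{1+5\delta}\,\|y\|\le|y|\le\|y\|$$
on that subspace. Since $\delta$ is arbitrarily small, this proves the theorem.

So fix a regular family $\mathcal F$. The idea is to make each $w_t$ a sum of all the pieces that might be needed to continue a vector of large $|\cdot|$-norm. By (5), including all of them costs only the factor $1/\theta$.

Let $\mathcal G$ be the regular family consisting of $\emptyset$ and the unions of nonempty sets $G_1<\dots<G_r$ with $|G_k|\le\min G_k$ and $\{\min G_k:k\le r\}\in\mathcal F$. Call a finitely supported $x\in Y$ *good* if its $n$-th coordinate lies in $\delta2^{-n}\mathbb Z$ for each $n$, and
$$\|x\|\le1,\qquad|x|\ge1-2\delta,\qquad\|Gx\|\le\delta\quad(G\in\mathcal G).$$
Every infinite $L\subset\mathbb N$ supports a good vector. To find one, apply Lemma 2 to $[y_n]_{n\in L}$, take a finitely supported unit vector with $|x|$ nearly maximal in the resulting subspace, and round its coordinates towards zero with total error less than $\delta$.

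Let $s(L)$ be the shortest initial segment of $L$ that supports a good vector. Choose such a vector $x_L$, and a functional $f_L$ on $Y$ of $|\cdot|$-dual norm one with $f_L(x_L)=|x_L|$. Make both choices depend only on $s(L)$. Note that $s(L')=s(L)$ whenever $L'$ begins with $s(L)$.

The following stabilization is of the type studied by López-Abad and Todorcevic [LAT].

**Lemma 6.** *There is an infinite $M\subset\mathbb N$ such that, for infinite $L,L'\subset M$:*

*(a) if $L$ and $L'$ have a common initial segment $u$, then $ux_L=ux_{L'}$;*

*(b) $\sum_{n\in M\setminus L}|f_L(y_n)|\le\delta$.*

*Proof.* We use the theorem of Nash-Williams [NW]: if the infinite subsets of an infinite set of integers are finitely coloured, and the colour of each is determined by a finite initial segment, then all infinite subsets of some infinite set have the same colour.

We choose decreasing infinite sets $M_0\supset M_1\supset\cdots$, with $n_k=\min M_{k-1}<\min M_k$. At stage $k\ge0$ we require the following for every $u\subset\{n_1,\dots,n_k\}$.

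1. If $k\ge1$, the $n_k$-th coordinate of $x_{u\cup L}$ is the same for all infinite $L\subset M_k$.
2. If $n\in M_k$ and $L\subset M_k$ is infinite with $n<L$, then $|f_{u\cup L}(y_n)|\le\delta2^{-k-1}$.

The first requirement can be met because the coordinate takes only finitely many values. For the second, colour $\{n\}\cup L$ according to whether the inequality holds. Suppose it failed on all infinite subsets of some infinite set. Taking $L$ far out, we would find a single functional of norm at most one that exceeds $\delta2^{-k-1}$ in absolute value on as many $y_n$ as we wish, all as far out as we wish. This contradicts (5). So the homogeneous colour is the desired one.

The set $M=\{n_1,n_2,\dots\}$ satisfies (a) by the first requirement. For (b), if $n_{k+1}\notin L$, apply the second requirement with $u=L\cap\{n_1,\dots,n_k\}$, and sum over $k$. ∎

We next define the pieces. Suppose we are given a finite $u\subset M$, a rational $a\ne0$, an integer $N\geq1$, and a tail $M'$ of $M$ lying after $u$. Put $L=u\cup M'$. Remove from $M'$ consecutive initial segments $A_1<A_2<\cdots$, each as short as possible subject to $\|A_kx_L\|>|a|$.

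If $N$ segments can be found, stop there and call the piece *ordinary*. Otherwise the remaining part of $x_L$ has norm at most $|a|$. In that case add one last nonempty segment, long enough that $u$ and the segments together contain $s(L)$, and call the piece *final*.

Let $A(u,a)$ be the union of the segments. Let $G(u,a)$ consist of the last points of those segments on which $x_L$ has norm greater than $|a|$. The piece itself is
$$w(u,a)=a^{-1}\big(A(u,a)\setminus G(u,a)\big)x_L.$$
It is a sum of at most $N$ successive vectors of norm at most one.

We now construct $w_1<w_2<\cdots$. Let $m_{t-1}$ be the largest index used before stage $t$, and let $\beta_{t-1}$ be the last point of the support of $y_{m_{t-1}}$ in the original basis. We start with $m_0=0$ and $\beta_0=1$. Choose $N_t\ge\beta_{t-1}/\delta$. Choose also a finite set $\Gamma_t$ of nonzero rationals which is $\theta\delta2^{-t}$-dense in $[-\gamma,\gamma]$ and contained in it.

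At stage $t$ we use only indices of $M$ greater than all of
$$t,\qquad4\beta_{t-1},\qquad1+\frac1{\theta\delta},\qquad1+2^{m_{t-1}}|\Gamma_t|N_t.$$
Using $N=N_t$, form one piece $w(u,a)$ for each $u\subset M\cap[1,m_{t-1}]$ and each $a\in\Gamma_t$, placing the sets $A(u,a)$ one after another. Let $w_t$ be the sum of these pieces and of one further vector $y_n$ with $n\in M$. By (5),
$$1\le\|w_t\|\le1/\theta.$$
Let $I_t=[\alpha_t,\beta_t]$ be the smallest interval containing the original supports of all the $y_n$ whose indices were used at stage $t$. These intervals and the integers $N_t$ satisfy the conditions of Lemma 5.

It remains to prove (7) for $y=\sum_{t\in F}a_tw_t$ with $F\in\mathcal F$. Rounding each $a_t$ into $\Gamma_t$ changes $y$ by at most $\delta$ in both norms. So assume that $a_t\in\Gamma_t$ and $\theta\|y\|\ge1+4\delta$. We must show that $|y|\ge1-4\delta$.

Start with $u=\emptyset$ and run through $t\in F$ in increasing order. At stage $t$, select the piece $w(u,a_t)$ of $w_t$, and replace $u$ by $u\cup A(u,a_t)$. At the end, let $L$ be the union of $u$ and a tail of $M$ beyond all these stages. Let $G$ be the union of the selected sets $G(u,a_t)$. Each of them has at most $N_t$ elements, all greater than $t$ and $N_t$. Hence $G\in\mathcal G$. By Lemma 6(a), the vector $x_L$ agrees on each selected set $A(u,a_t)$ with the vector used to define that piece. Consequently
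$$Ly=ux_L-Gx_L.\tag{8}$$

Suppose that all selected pieces are ordinary. For each $t\in F$, the vector $x_L$ then has $N_t$ successive parts in $I_t$, each of norm greater than $|a_t|$. Averaging their norming functionals gives an $N_t$-average $g_t$, supported in $I_t$, with $g_t(x_L)\ge|a_t|$.

Choose $g\in B(T_\theta)$ with $g(y)=\|y\|$. Put $b_t=\|I_tg\|_T$ for $t\in F$, and $b_t=0$ otherwise. By Lemma 5(a), $\nu(b)\le1$. As $\alpha_1>1+1/(\theta\delta)$, at most $1/(\theta\delta)$ of the $b_t$ exceed $\delta$. Their contribution to $\sum|a_t|b_t$ is at most $\gamma/(\theta\delta)=\delta$. Let $b'$ be obtained from $b$ by deleting them. Lemma 5(b) gives
$$\theta\|y\|\le\sum|a_t|b_t\le\delta+\Big(\sum b'_tg_t\Big)(x_L)\le\delta+\delta+(1+\delta),$$
contrary to our assumption.

Some selected piece is therefore final. Then $s(L)\subset u$, so $ux_L=x_L$. The coordinates of $y$ are at most $1$ in absolute value and vanish outside $M$. By (8) and Lemma 6(b),
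$$|y|\ge f_L(y)\ge|x_L|-\|Gx_L\|-\sum_{n\in M\setminus L}|f_L(y_n)|\ge1-4\delta.$$
This proves (7), and with it Theorem 3. ∎

---

We close with a few remarks and questions. Applied to $\ell_2$, Theorem 2 gives a proof of the Odell–Schlumprecht theorem that uses no auxiliary space. Condition (L) cannot be dropped from that theorem: $T^*$ satisfies (S), because $T$ satisfies (L), and yet it has bounded distortion.

Maurey asked whether a uniformly convex lattice is itself arbitrarily distortable. The Corollary answers this for spaces with an unconditional basis, the special case singled out in [Ma]. We do not know the answer for all separable uniformly convex spaces.

By Theorem 1, every space of bounded distortion contains $\ell_1$ or an asymptotic-$c_0$ subspace. By Theorem 3, every real number greater than $1$ is the exact distortion of a reflexive space of the second kind. It remains to decide which asymptotic-$c_0$ spaces have bounded distortion. Must such a space contain a basic sequence for which, as in $T^*$, normalized block sequences supported in the same successive intervals are uniformly equivalent?
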